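\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\half}{\tfrac12}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{propositionA}{Proposition A}
\newtheorem*{propositionB}{Proposition B}
\newtheorem*{remark}{Remark}

\begin{document}

\title{The best short mollifier of $\zeta(s)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how well $\zeta(s)$ can be mollified in mean square by a Dirichlet polynomial of length $T^\theta$ with arbitrary real frequencies. As $\theta\to0$ the minimum is asymptotic to $1/(\theta\sqrt{\pi\log(1/\theta)})$, whereas with integer frequencies it is $1/\theta$. The gain comes from critical multiplicative chaos. For the $2k$-th moment with $k>1$ the minimum is $\theta^{1-2k+o(1)}$. The results are unconditional.
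\end{abstract}

\maketitle

\section{Introduction}

A mollifier is a function $M(s)$ that damps the oscillations of $\zeta(s)$ on the critical line. Its quality is measured by
$$
\mathcal I(M):=\frac1T\int_T^{2T}\big|1-\zeta(\half+it)M(\half+it)\big|^2\,dt .
$$
The classical mollifiers are the Dirichlet polynomials
\begin{equation}\label{classical}
M(s)=\sum_{n\le T^\theta}\frac{a(n)}{n^s},\qquad a(1)=1,\quad a(n)\ll n^{\varepsilon}.
\end{equation}
Levinson's choice $a(n)=\mu(n)(1-\log n/\log T^\theta)$ gives $\mathcal I\sim1/\theta$. Conrey \cite{Conrey} proved this for $\theta<\frac47$, and Farmer \cite{Farmer} conjectured it for all $\theta$. In the other direction Radziwi\l\l{} \cite{Rad} proved that $\mathcal I\ge c/\theta$ for all $\theta>0$ and all $M$ as in (\ref{classical}). His paper also contains Soundararajan's proof, based on the formula of \cite{BCH}, that $1/\theta$ is the exact minimum when $\theta<\half$.

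When a mollifier is inserted in Littlewood's lemma, it does not matter that its frequencies are logarithms of integers. What matters is that $\log|M|$ is not negative on average. So let $\mathcal M_\theta$ be the class of finite sums over \emph{real} numbers $\lambda$,
$$
M(s)=\sum_{1\le\lambda\le T^\theta}\frac{a(\lambda)}{\lambda^s},\qquad
\sum_\lambda|a(\lambda)|\le T^{10},\qquad
\int_T^{2T}\log|M(\half+it)|\,dt\ge-\sqrt T .
$$
For $\theta\le1$ this class contains (\ref{classical}), by Littlewood's lemma. Radziwi\l\l{} observes that his bound extends to real frequencies if $\theta$ stays away from zero. We show that it fails as $\theta\to0$, and we find the true minimum.

\begin{theorem}\label{T1}
Let $\varepsilon>0$. If $0<\theta<\theta_0(\varepsilon)$ and $T>T_0(\theta)$, then
$$
\frac{1-\varepsilon}{\theta\sqrt{\pi\log(1/\theta)}}\le\inf_{M\in\mathcal M_\theta}\mathcal I(M)\le\frac{1+\varepsilon}{\theta\sqrt{\pi\log(1/\theta)}} .
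$$
The upper bound is achieved by a mollifier with $a(1)=1$ for which the mean of $\zeta(\half+it)M(\half+it)$ over $[T,2T]$ tends to $1$ as $T\to\infty$.
\end{theorem}

Thus Levinson's mollifier can be beaten by an unbounded factor with no increase in length. To see why, cut $[T,2T]$ into intervals of length $1/(\theta\log T)$. With Levinson's mollifier the mean square on such an interval is about $1/\theta$ on average. But this average comes from rare intervals, and the typical value is smaller by a factor $\sqrt{\log(1/\theta)}$. A mollifier with real frequencies can be made small on the rare intervals at little cost to $\int\log|M|$.

For higher moments the gain is a power of $\theta$. Mollifiers of the usual shape are expected to give a $2k$-th moment of order $\theta^{-k^2}$. The optimal exponent is instead linear in $k$, as in the freezing transition of Fyodorov, Hiary and Keating \cite{FHK}.

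\begin{theorem}\label{T2}
Let $k>1$ be real. If $0<\theta<\theta_0(k)$ and $T>T_0(\theta,k)$, then
$$
\inf_{M\in\mathcal M_\theta}\frac1T\int_T^{2T}\big|1-\zeta(\half+it)M(\half+it)\big|^{2k}dt
=\theta^{1-2k}\exp\Big(O_k\big((\log1/\theta)^{2/3}\big)\Big).
$$
\end{theorem}

\begin{remark}
These theorems concern short mollifiers, and the extremal coefficients are not explicit. They do not settle Farmer's conjecture, nor do they determine the minimum over the class (\ref{classical}) for large $\theta$.
\end{remark}

Throughout we write
$$
L=\log T,\qquad \ell=\log(1/\theta),\qquad y=T^\theta,\qquad \tau=\theta L,\qquad N=\tau T/2\pi .
$$
Limits are taken as $\theta\to0$, with $T$ sufficiently large in terms of $\theta$. Only countably many estimates are used, so one threshold $T_0(\theta)$ serves for all of them. We take $t$ uniformly at random in $[T,2T]$ and put $s_x=\half+it-ix/\tau$. Measures on $\R$ carry the vague topology, intervals are bounded and non-degenerate, and $\gamma$ is Euler's constant.

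Theorem \ref{T1} rests on two propositions. The first identifies the local behaviour of $|\zeta|^2$ with the critical Gaussian multiplicative chaos $\nu$, which is defined in Lemma \ref{chaos}.

\begin{propositionA}
Let $E(s)=\prod_{p\le y}(1-p^{-s})^{-1}$. The random measure
$$
\Xi(dx)=e^\gamma\,\theta\sqrt{\pi\ell}\;\big|\zeta(s_x)/E(s_x)\big|^2\,dx
$$
converges in law to $\nu$. Moreover $\E|\log\Xi(I)|^k\ll_{I,k}1$ for every interval $I$ and every $k\ge1$.
\end{propositionA}

The link between $\zeta$ and multiplicative chaos goes back to \cite{FHK} and to Saksman and Webb \cite{SW}, who conjectured convergence of this kind on intervals of fixed length. Harper \cite{Harper} proved the corresponding upper bound. We understand that Harper, Saksman and Webb have announced convergence on intervals of fixed length. For random multiplicative functions see \cite{GW,HKK}. We need much shorter intervals and control of both tails of $\log\Xi$, and we prove Proposition A directly.

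The second proposition says that Szeg\H o's extremal problem depends only on local behaviour. For a measure $\mu$ on the unit circle and $q\ge2$ put
$$
h_{n,q}(\mu)=\min\Big\{\int|F|^q\,d\mu:\ F\text{ a polynomial},\ \deg F\le n,\ F(0)=1\Big\},\qquad h_n=h_{n,2}.
$$
Let $z_0$ be uniform on the circle and independent of $\mu$. The \emph{magnification} of $\mu$ is the $2\pi N$-periodic measure on $\R$ given, for $|I|<2\pi N$, by $\tilde\mu(I)=2\pi N\,\mu\{z_0e^{ix/N}:x\in I\}$.

\begin{propositionB}
Let $N\to\infty$ along a sequence, and let $\mu_1,\mu_2$ be random measures on the circle depending on $N$. Put $A_i=\tilde\mu_i([0,1])$ and $\sigma_i=\tilde\mu_i/A_i$. Suppose that $\log A_i$ is integrable, that $\sigma_1$ and $\sigma_2$ converge in law to the same limit, and that for every interval $I$
\begin{equation}\label{tame}
\E|\log\sigma_i(I+x)|^8\ll_I\log^4(2+|x|)\qquad(x\in\R).
\end{equation}
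Then for fixed $\half\le s<s'\le\frac32$,
$$
\E\log\frac{h_{sN}(\mu_1)}{A_1}\ \ge\ \E\log\frac{h_{s'N}(\mu_2)}{A_2}-o(1).
$$
\end{propositionB}

The proof compares Christoffel functions, in the spirit of Lubinsky \cite{Lub}. We apply Proposition B to $|\zeta|^2$ and to the critical chaos on the circle. The extremal problem for the latter is solved by a theorem of Chhaibi and Najnudel \cite{CN}.

\section{Key ideas}

We wrap $[T,2T]$ around the circle by $z=e^{-2\pi it/T}$. Given $q\ge2$ and $B>0$, let $\mu_B$ be the image of $(|\zeta(\half+it)|^q+T^{-B})\,dt/T$. Mollifiers then become polynomials.

\begin{lemma}\label{wrap}
Let $\mathcal J_q=\inf_{M\in\mathcal M_\theta}\frac1T\int_T^{2T}|\zeta M(\half+it)|^q\,dt$. For fixed $\delta>0$, as $T\to\infty$,
$$
(1-\delta)\,h_{(1+\delta)N,q}(\mu_{11q})-o(1)\ \le\ \mathcal J_q\ \le\ h_{N,q}(\mu_{1/4}).
$$
\end{lemma}

\begin{proof}
Let $F$ be extremal for $h_{N,q}(\mu_{1/4})$, and define $M(\half+it)=F(e^{-2\pi it/T})$. This is a sum over $\lambda=e^{2\pi j/T}\le T^\theta$ with $a(1)=1$. Jensen's formula gives $\int\log|M|\ge0$. Since $\zeta(\half+it)\ll T^{1/4}$, we have $\|F\|_q^q\le T^{1/4}h_{N,q}\ll T^{(q+1)/4}$, which bounds the coefficients. So $M\in\mathcal M_\theta$, and the upper bound follows.

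Now let $M\in\mathcal M_\theta$. Put $W(u)=\exp(-\delta'((u-1)(2-u))^{-1/2})$ on $[1,2]$, so that $\int_1^2\log W=-\pi\delta'$. Expand $g(t)=W(t/T)M(\half+it)$ in a Fourier series in $z$. The terms $z^j$ with $j\notin[-\sqrt T,N+\sqrt T]$ contribute less than $1/T$. Let $F_1$ be the sum of the other terms. By the Fej\'er--Riesz theorem there is a polynomial $F$ of degree at most $N+2\sqrt T$, with no zeros in the closed disc, such that $|F|^2=|F_1|^2+1/T$ on the circle. Then
$$
(1+T^{-1/2})^{-1}|g|\le|F|\le|M|+2T^{-1/2}.
$$
The first inequality gives $\log|F(0)|\ge-\pi\delta'-o(1)$. The second, with $|M|\le T^{10}$, gives $\|F\|_{L^q(\mu_{11q})}\le(\frac1T\int|\zeta M|^q)^{1/q}+o(1)$. Take $\delta'$ small.
\end{proof}

Fix an entire function $\kappa$ whose Fourier transform equals $1$ on $[-2,2]$ and vanishes outside $[-3,3]$. Taking the transform in a Gevrey class, we can arrange that $\kappa(\xi),\kappa'(\xi)\ll_Y e^{-|\xi|^{2/3}}$ for $|\Im\xi|\le Y$. For a constant $c=c(q)\in(0,1)$, chosen in the next proof, put
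$$
I_j=[cj,cj+c),\qquad \Gamma(\sigma)=\sup_{j\in\mathbb Z}\big(|\log\sigma(I_j)|-|cj|^{1/2}\big).
$$
If $u\ge0$ and $\E(|\log\sigma(I_j)|-u)_+^8\ll\log^4(2+|j|)$, then
\begin{equation}\label{Gam}
\E(\Gamma(\sigma)-u)_+^2\ll1+\sum_{j\ne0}|j|^{-3}\log^4(2+|j|)\ll1 .
\end{equation}

\begin{lemma}\label{sampling}
If $f$ is bounded on $\R$ with spectrum in $[-2,2]$, then for $|\Im\xi|\le Y$,
$$
|f(\xi)|^q\ll_{q,Y}e^{\Gamma(\sigma)+2|\xi|^{1/2}}\int_\R|f(x)|^qe^{-|x|^{1/2}}d\sigma(x).
$$
\end{lemma}

\begin{proof}
Let $\omega(x)=e^{-2|x|^{1/2}}$, so that $\omega(x)\le\omega(x')e^{2|x-x'|^{1/2}}$. From $f=f*\kappa$ and H\"older's inequality,
$$
|f(\xi)|^q\ll e^{2|\xi|^{1/2}}\int|f|^q\omega,\qquad\int|f'|^q\omega\ll\int|f|^q\omega .
$$
Also $\int_{I_j}|f|^q\le2^qc\inf_{I_j}|f|^q+(2c)^q\int_{I_j}|f'|^q$. Multiply by $\omega(cj)$ and sum over $j$. If $c$ is small the derivative terms are absorbed, leaving $\int|f|^q\omega\ll\sum_j\omega(cj)\inf_{I_j}|f|^q$. Finally $\inf_{I_j}|f|^q\le e^{\Gamma(\sigma)+|cj|^{1/2}}\int_{I_j}|f|^qd\sigma$.
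\end{proof}

Let $z(p)$ be independent and uniform on the circle, extend $z$ completely multiplicatively, and write $\E_z$ for the expectation in this model. Call $F=\sum c(a,b)z(a)\overline{z(b)}$ \emph{short} if $a\le T^\alpha$ and $b\le T^\beta$ throughout, where $\alpha+\beta<1$ and $\alpha,\beta$ do not depend on $T$. Putting $z(n)=n^{-it}$ makes $F$ a function of $t$.

\begin{lemma}\label{mv}
If $F$ is short then $\E|F|^2=(1+o(1))\E_z|F|^2$ as $T\to\infty$.
\end{lemma}

\begin{proof}
The distinct values of $\log(a/b)$ are $\half T^{-\alpha-\beta}$-spaced. Apply the mean value theorem of Montgomery and Vaughan \cite{MV}.
\end{proof}

By polarization, $\E F=\E_zF+o(1)$ if $\E_z|F|^2$ is also bounded. We often combine Lemma \ref{mv} with the inequality
\begin{equation}\label{sob}
\sup_I|F|^{2k}\ll_I\int_I\big(|F|^{2k}+k|F|^{2k-1}|F'|\big)\,dx .
\end{equation}

Sums over primes $p>y$ are modelled by Gaussian fields. Let $\mathbf B$ be a complex Brownian motion with $\E|\mathbf B(u)|^2=u$, and let $g_n$ be independent standard complex Gaussians. Put
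$$
G_m(x)=G_{\infty,m}(x)=2\Re\int_1^{e^m}e^{ixu}\frac{d\mathbf B(u)}{\sqrt u},\qquad
G_{N,m}(x)=2\Re\sum_{N<n\le Ne^m}\frac{g_ne^{ixn/N}}{\sqrt n},
$$
and $\nu_{N,m}=\sqrt{\pi m}\,\exp(G_{N,m}-\half\E G_{N,m}^2)\,dx$. Note that $\E G_m^2=2m$.

We use three known results. In each of them a field $G$ is exponentiated as $\exp(G-\half\E G^2)$.
\begin{enumerate}
\item[(F1)] If a field has covariance $2\log(1/|x-x'|)$ plus a smooth function, then $\sqrt m$ times the exponential of its mollification at scale $e^{-m}$ converges in probability to a non-trivial, non-atomic measure \cite[Theorem 5.3]{JSW}.
\item[(F2)] Take two sequences of smooth Gaussian fields on a compact interval, exponentiated against the same reference measures. Suppose the differences of the covariances are uniformly bounded, and tend to $0$ uniformly on $|x-x'|>\delta$ for each $\delta>0$. If one sequence of measures converges in law to a non-atomic limit, then the other converges to the same limit \cite[Theorem 1.1]{JS}.
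\item[(F3)] The following limit exists in probability, and in $L^p$ for $0<p<1$ \cite[Theorem 1.3]{JS}:
$$
\mu_*=\lim_{K\to\infty}\sqrt{\pi\log K}\,\exp\Big(2\Re\sum_{n\le K}\frac{g_nz^n}{\sqrt n}-\sum_{n\le K}\frac1n\Big)\frac{|dz|}{2\pi}.
$$
\end{enumerate}

\begin{lemma}\label{chaos}
Let $m\to\infty$, and let $N\to\infty$ or $N=\infty$. Then $\nu_{N,m}$ converges in law to a non-atomic random measure $\nu$. For every interval $I$ and all large $N,m$,
$$
\E\,\nu_{N,m}(I)^{1/2}+\E\,\nu_{N,m}(I)^{-1}\ll_I1 .
$$
\end{lemma}

\begin{proof}
The function $2\int_1^\infty\cos(xu)\,du/u-2\log(1/|x|)$ is smooth. Cutting the integral off at $e^m$ sharply rather than by mollification changes it by $O(1)$, and by $o(1)$ away from $x=0$. Replacing the integral by the sum that defines the covariance of $G_{N,m}$ changes it by $O(1/N)$ for bounded $x$. So the convergence follows from (F1) and (F2).

On $I$ the covariance is $-2\log(|x-x'|+e^{-m})+O(1)$. The same is true on an arc for the field in (F3) with $K=e^m$. So Kahane's convexity inequality (see \cite[\S2]{JS}) bounds the moment of order $\half$.

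Next, $\log\nu_{N,m}(I)$ is a convex function of the field. By Ehrhard's inequality \cite{Ehr}, used as in \cite{PV}, the function $u\mapsto\Phi^{-1}(\PP(\log\nu_{N,m}(I)\le u))$ is concave, where $\Phi$ is the normal distribution function. Since $\nu$ is stationary and non-trivial, there are fixed $u_1<u_2$ and $\delta>0$ such that the probability is at most $1-2\delta$ at $u_1$ and at least $1-\delta$ at $u_2$. By concavity it has Gaussian decay as $u\to-\infty$, uniformly in $N$ and $m$.
\end{proof}

\begin{lemma}\label{exact}
We have $\E\log h_n(\mu_*)=-\log n+o(1)$ as $n\to\infty$.
\end{lemma}

\begin{proof}
Let $\mu'$ be the critical chaos on the circle in the derivative normalization. Then $\mu_*=\sqrt2\,\mu'$, by \cite{DRSV,Powell}. The measure called $GMC^1$ in \cite{CN} is $2\sqrt2\,\mu'$, by \cite{APS}. By the Main Theorem of \cite{CN} and its corollaries, $GMC^1$ has total mass distributed as $2/\mathbf e$, with $\mathbf e$ standard exponential (see also Remy \cite{Remy}), and its Verblunsky coefficients satisfy $|\alpha_j|^2\sim\mathrm{Beta}(1,j+1)$. Now $h_n$ is the total mass times $\prod_{j<n}(1-|\alpha_j|^2)$; see \cite[\S1.5]{Simon}. Hence
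$$
\E\log h_n(\mu_*)=\E\log(1/\mathbf e)-\sum_{j=0}^{n-1}\frac1{j+1}=-\log n+o(1).\qedhere
$$
\end{proof}

\section{Proof of Proposition A}

Put
$$
\Delta=(\log\ell)^2,\qquad\epsilon=e^{-\Delta},\qquad m=\lfloor\ell-\Delta^2\rfloor,\qquad\eta=\theta e^m\asymp e^{-\Delta^2}.
$$
We say that an event holds \emph{almost always} if it fails with probability $\ll_A\ell^{-A}$ for every $A$. Fix an interval $I$ and a smooth function $f\ge0$, not identically zero, supported in $I$. Implied constants may depend on both. Dirichlet series are evaluated at $s_x$, and suprema are over $x\in I$.

\subsection{Separating the large primes}

Let $w$ be smooth and supported in $[-1,\half+\epsilon]$, with $w=1$ on $[-\half,\half-\epsilon]$ and $w^{(j)}\ll_j\epsilon^{-j}$. On $[0,1]$ let it be non-increasing, with $w(u)+w(1-u)=1$. Put $w_0(u)=w(u+2\epsilon)$ and
$$
D=\sum_nw\Big(\frac{\log n}L\Big)n^{-s},\qquad
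R=\sum_{p\mid n\Rightarrow p>T^\eta}w_0\Big(\frac{\log n}L\Big)n^{-s},\qquad
P=\sum_{y<p\le T^\eta}p^{-s}.
$$
Let $S=2\Re P$, $r=\E_z|R|^2$ and $U=|R|^2/r$. For a function $\psi$ on $\R$ define
$$
Z[\psi]=\sqrt{\pi\ell}\,e^{-m}\int f\,\psi(S)\,U\,dx,\qquad
Z^*[\psi]=\sqrt{\pi\ell}\,e^{-m}\int f\,\psi(G_m)\,dx .
$$
Thus $Z^*[\exp]=\sqrt{\ell/m}\;\nu_{\infty,m}(f)$. Write $\zeta(s)=\chi(s)\zeta(1-s)$.

\begin{lemma}\label{approx}
Almost always we have $\sup|S|\le20\ell$, $\ \theta\int_Ie^S|R|^2dx\ll\epsilon^{-1/10}$,
\begin{equation}\label{split}
\theta\int_I\Big|\frac\zeta E-e^PR-\chi\,\frac{\overline E}E\,\overline{e^PR}\Big|^2dx\ll\epsilon^{9/10},
\end{equation}
and $\Xi(f)=Z[\exp]+O(\epsilon^{1/3})$. Moreover $\PP(\Xi(f)>\ell^{A+1})\ll_A\ell^{-A}$.
\end{lemma}

\begin{proof}
\emph{Step 1: the functional equation.} Average the approximate functional equation \cite[Theorem 4.15]{Tit}, with first sum of length $T^u$, against $-w'(u)\,du$ on $[0,1]$. The first sum becomes $D$. The second acquires the weight $w(\log n/L-\delta)$, where $\delta=\log(t/2\pi T)/L$ and $|\delta|\le2/L$. Hence
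\begin{equation}\label{afe}
\zeta=D+\chi\overline D+V,\qquad
|V|\ll T^{-1/5}+\int_{-2/L}^{2/L}\Big|\sum_nw'\Big(\frac{\log n}L-u\Big)n^{-s}\Big|\,du .
\end{equation}
By Lemma \ref{mv} and (\ref{sob}), $\E\sup|V|^2\ll_\theta1/L$ and $\E\sup|\log|E||^{2k}\ll_k(\log L)^k$. So as $T\to\infty$,
\begin{equation}\label{V}
\sup|V/E|\to0\ \text{ in probability},\qquad\E(\log^+\sup|V/E|)^k\to0 .
\end{equation}

\emph{Step 2: the small primes.} We approximate $1/E$ by a Brun--Hooley sieve; compare \cite{RS}. For $j\ge0$ let $\mathcal P_j$ be the set of primes in $(y^{2^{-j-1}},y^{2^{-j}}]$, and put $P_j=\sum_{p\in\mathcal P_j}p^{-s}$. Note that $\sum_{p\in\mathcal P_j}1/p\ll1$. Let $\Lambda_j=\sum\mu(d)d^{-s}$, summed over products $d$ of at most $k_j=(j+1)\ell^2$ primes of $\mathcal P_j$. Then $\Lambda=\prod_j\Lambda_j$ has length at most $y^{4\ell^2}$. Cauchy's estimate on $|v|=2$ for the polynomial $\prod_{\mathcal P_j}(1-vp^{-s})$ gives
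\begin{equation}\label{brun}
\Lambda_j\prod_{p\in\mathcal P_j}(1-p^{-s})^{-1}=1+O\big(2^{-k_j}e^{3|P_j|}\big).
\end{equation}
Let $J\ge0$ be the least integer such that $\sup|P_j|\le k_j/10$ for all $j\ge J$. Since $\E\sup|P_j|^{2k}\ll_k1$,
\begin{equation}\label{Jtail}
\PP(J=j)\ll_A(\ell j)^{-A}\qquad(j\ge1).
\end{equation}
So almost always $J=0$, and then $\Lambda E=1+O(\theta)$ on $I$.

\emph{Step 3: the random model.} In this step norms refer to $\E_z$, and we may take $x=0$. By (\ref{brun}) and independence, $\|\Lambda E-1\|_4\ll2^{-\ell^2}$. Let $E_1(v)$, $E_2(v)$, $E_3(v)$ be the products of $(1-z(p)p^{-1/2-iv/L})^{-1}$ over $p\le y$, over $y<p\le T^\eta$, and over $T^\eta<p\le T$. By Mertens' theorem $\|E_2\|_2^2\sim e^m$ and $\|E_3\|_2^2\sim1/\eta$. Write $w(u)=\int\check w(v)e^{-iuv}dv$, so that $\int|\check w(v)|(1+|v|)^Cdv\ll\epsilon^{-C-2}$. Then
\begin{equation}\label{fourier}
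D/E=\int\check w(v)\,\varrho(v)E_2(v)E_3(v)\,dv,\qquad\varrho(v)=E_1(v)/E_1(0).
\end{equation}
The factor of $\varrho(v)$ at $p$ has mean $1$. Its second and fourth absolute moments are $1+O(p^{-1}\min(1,|v\log p/L|^2))$. Hence $\|\varrho(v)\|_4\le(1+\theta|v|)^C$ and $\|\varrho(v)-1\|_2^2\ll\theta(1+|v|)^{2C}$. Also
$$
\|E_2(v)-E_2(0)\|_2^2=2\|E_2\|_2^2\Big(1-\Re\prod_{y<p\le T^\eta}\frac{1-p^{-1}}{1-p^{-1-iv/L}}\Big)\ll e^m\eta|v| .
$$
Let $R_w$ be $R$ with $w$ in place of $w_0$. From (\ref{fourier}) and independence,
$$
\|D/E\|_4\ll\theta^{-2},\qquad\|D/E-E_2(0)R_w\|_2^2\ll\theta^{-1}\eta\,\epsilon^{-O(1)}\ll\epsilon/\theta .
$$
By Buchstab's theorem, the sum of $1/n$ over $n\le T^u$ with no prime factor up to $T^\eta$ is $e^{-\gamma}u/\eta+O(1)$, for $0\le u\le1$. Therefore
\begin{equation}\label{r}
r=(\half+O(\epsilon))e^{-\gamma}/\eta,\qquad\|R_w-R\|_2^2\ll\epsilon/\eta .
\end{equation}
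Let $\mathcal E=\sum_{j\le\ell^2}P^j/j!$. Since $P$ is sub-Gaussian with variance at most $\ell$, and $\|E_2(0)-e^P\|_2=o(1)$, we have $\|E_2(0)-\mathcal E\|_2\le\theta$. Together these estimates give $\|D\Lambda-\mathcal ER\|_2^2\ll\epsilon/\theta$. By Lemma \ref{mv}, uniformly in $x\in\R$,
\begin{equation}\label{L2}
\E|D\Lambda-\mathcal ER|^2\ll\epsilon/\theta,\qquad\E|\mathcal ER|^2+\E|D\Lambda|^2\ll1/\theta .
\end{equation}

With $k=\lceil\ell\rceil$, Lemma \ref{mv} and (\ref{sob}) give $\E\sup|P|^{2k}\ll k\theta^{-1}k!\,\ell^k$. So almost always $\sup|P|\le10\ell$, and then $\mathcal E=e^P(1+O(\theta))$. Apart from the formula for $\Xi(f)$, every assertion of the lemma now follows from (\ref{afe}), (\ref{V}), Step 2, (\ref{L2}) and Markov's inequality.

\emph{Step 4: the cross term.} Insert (\ref{split}) in $\Xi(f)$ and expand the square. By (\ref{r}) the two square terms give $(1+O(\epsilon))Z[\exp]$. It remains to bound the cross term. We have $\chi(s_x)=\chi(s_0)e^{ix\log(t/2\pi)/\tau}+O(1/T)$. So, up to an admissible error, the cross term is $\ll\theta\sqrt\ell\,|\int gF\,dx|$, where
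$$
g=fE/\overline E,\qquad F=e^{-ix\log(t/2\pi)/\tau}(\mathcal ER)^2 .
$$
As a function of $x$, $F$ has all its frequencies below $-\epsilon/\theta$. Hence $F=(F*K)''$ for a kernel $K$ with $\|K\|_1\ll(\theta/\epsilon)^2$, and $\int gF=\int g''\cdot(F*K)$. By (\ref{L2}), $\E\int_I|F*K|\ll\theta/\epsilon^2$. The $x$-derivatives of $\log E$ have bounded mean square, so almost always $\sup|g''|\le1/\epsilon$. The cross term is therefore almost always $O(\theta)$.
\end{proof}

On the exceptional events we use a cruder bound.

\begin{lemma}\label{crude}
Almost always $\sup|\zeta/E|^2\le\theta^{-2}\epsilon^{-1}$. For every $k\ge1$,
$$
\E\big(\log^+\sup|\zeta/E|\big)^k+\E\Big(\int_I\big|\log|\zeta/E|\big|\,dx\Big)^k\ll_k\ell^k .
$$
\end{lemma}

\begin{proof}
By (\ref{L2}) and (\ref{sob}), $\E\sup|D\Lambda|^2\ll\theta^{-2}$. With (\ref{afe}) and (\ref{V}) this gives the first claim.

Let $\Lambda^{(j)}=\prod_{i\ge j}\Lambda_i$. Use (\ref{brun}), and (\ref{fourier}) with $y^{2^{-j}}$ in place of $y$. Then H\"older's inequality, Lemma \ref{mv} and (\ref{sob}) give $\E\sup|D\Lambda^{(j)}|^2\ll(2^j/\theta)^{O(1)}$. On the event $J=j$,
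$$
\log^+\sup|D/E|\le\log^+\sup|D\Lambda^{(j)}|+\sum_{i<j}\sup|P_i|+O(j+1).
$$
The right side has $L^{2k}$ norm $\ll_k\ell+j$. Summing over $j$ with Cauchy--Schwarz and (\ref{Jtail}), and using (\ref{V}), we bound the first expectation.

For the second we use the theorem of Selberg and Tsang \cite[Chapter 5]{Tsang}. It states that for each integer $k\ge1$ there is $0<\delta<1/k$ with
$$
\frac1T\int_T^{2T}\Big|\log\zeta(\half+it)-\sum_{p\le T^\delta}p^{-1/2-it}\Big|^{2k}dt\ll_k1 .
$$
By Lemma \ref{mv}, the $2k$-th moment of $\sum_{p\le T^\delta}p^{-s}-\log E$ is $\ll_k\ell^k$.
\end{proof}

\subsection{Passing to the Gaussian field}

Lemma \ref{mv} gives only two moments of $Z$, and these do not determine its law. We get around this by finding a very short polynomial $Q$ for which $Q\cdot(1+Z/b)$ is close to $1$ in mean square. That needs only two moments of $Z$, and it forces $Q$ to approximate $b/(b+Z)$. The highest values of $S$ must be removed first. For $0\le H\le30\ell$ put
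$$
\psi_H(u)=\frac{e^u}{1+e^{u-H}},\qquad\psi^\flat=\psi_{2m-\Delta^3},\qquad\psi^\sharp=\psi_{30\ell}-\psi^\flat .
$$

\begin{lemma}\label{transfer}
\begin{enumerate}
\item[(a)] For $\epsilon\le b\le1/\epsilon$, $\ \displaystyle\E\frac b{b+Z[\psi^\flat]}=\E\frac b{b+Z^*[\psi^\flat]}+O(\epsilon)$.
\item[(b)] For $0<\delta\le1$, $\ \PP(Z[\psi^\sharp]>\delta)\ll\delta^{-1}\big(\E\min(1,Z^*[\psi^\sharp])+\theta\big)$.
\item[(c)] $\E Z[\psi_H]\le\E Z^*[\psi_H]+\theta$, and $\E\psi_H(S)\le e^m+1$ for $x\in I$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\psi$ be $\psi_H$ or $\psi^\sharp$. It is analytic and $O(e^{30\ell})$ in $|\Im u|\le1$. Also $\psi(u+v)\ll\psi(u)$ for real $u$ and $|v|\le1$, so $|\psi^{(j)}|\ll j!\,\psi$ on $\R$.

\emph{Step 1: the correlations of $U$.} In the random model $R(s_x)=\int\check w_0(v)E_3(v-x/\theta)\,dv$. Put $\varkappa(v)=\int_\eta^1e^{-iuv}du/u$, so that $|\varkappa(v)|\le\min(\log(1/\eta),2/(\eta|v|))$. As $T\to\infty$,
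$$
\E_zE_3(v_1)\overline{E_3(v_2)}E_3(v_3)\overline{E_3(v_4)}\to
e^{\varkappa(v_1-v_2)+\varkappa(v_3-v_4)+\varkappa(v_1-v_4)+\varkappa(v_3-v_2)}
$$
boundedly. Hence $\E_zU^2\le\eta^{-5}$, and
$$
|\mathrm{Cov}_z(U(0),U(x))|\le2\eta^{-4}\|\check w_0\|_1^2\iint|\check w_0(v)\check w_0(v')\,\varkappa(v-v'+x/\theta)|\,dv\,dv'+o(1).
$$
Since $\int_{I-I}|\varkappa(v+x/\theta)|\,dx\ll\theta\ell/\eta$ uniformly in $v$, we get
\begin{equation}\label{cov}
\int_{I-I}|\mathrm{Cov}_z(U(0),U(x))|\,dx\le\theta\eta^{-7}.
\end{equation}

\emph{Step 2: a hybrid model.} Let $\E'$ be the expectation in which $S$ is replaced by $G_m$, while $U$ comes from the random model and is independent of $\mathbf B$. Let $Q$ be a real polynomial of degree at most $\ell^7$ in the real and imaginary parts of finitely many variables $\int_\alpha^\beta d\mathbf B(u)/\sqrt u$, with $1\le\alpha<\beta\le e^m$. Suppose $Q$ does not depend on $T$ and $\E'Q^2\le4$. We also view $Q$ as a function of $t$, by replacing these variables with $\sum_{y^\alpha<p\le y^\beta}p^{-1/2-it}$. We claim that the quantities
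\begin{equation}\label{list}
\E Q,\quad\E Q^2,\quad\E\psi(S),\quad\E Q^2Z[\psi],\quad\big(\E|1-Q(1+Z[\psi]/b)|^2\big)^{1/2}
\end{equation}
change by $O(e^{-\ell^2})$ when $\E$ is replaced by $\E'$.

Suppose first that $\psi$ is replaced by a polynomial of degree at most $2\ell^{20}$. Since $R$ has length $T^{1/2-\epsilon}$ and $\eta\ell^{21}<\epsilon$, everything involved is short, and Lemma \ref{mv} replaces $\E$ by $\E_z$. In that model $U$ is independent of the sums over $p\le T^\eta$. The joint moments of these sums tend to the Gaussian ones, by Mertens' theorem. So the error is $o(1)$ as $T\to\infty$.

Now let $d=2\lceil\ell^{20}/2\rceil$. By Bernstein's theorem on the approximation of analytic functions, there is a real polynomial $\tilde\psi$ of degree $d$ within $e^{-\ell^8}$ of $\psi$ on $[-\ell^{11},\ell^{11}]$. Chebyshev's bound for the growth of $\tilde\psi$ outside this interval gives
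$$
|\psi(u)-\tilde\psi(u)|\le\psi_{\rm err}(u):=e^{-\ell^8}+(4u/\ell^{11})^d\qquad(u\in\R).
$$
The errors made in replacing $\psi$ by $\tilde\psi$ are bounded by similar expressions involving the polynomial $\psi_{\rm err}$. So they too can be computed with $\E'$. There $\|\psi_{\rm err}(G_m)\|_4\ll e^{-\ell^8}$, and $\|Q\|_4\ll3^{\ell^7}$ by hypercontractivity. The claim follows. Taking $Q=1$ gives (c).

\emph{Step 3: the choice of $Q$.} Let $Z^*=Z^*[\psi]$ and $\phi=b/(b+Z^*)$. Let $\nabla$ be the Malliavin derivative with respect to $\mathbf B$, and $|\cdot|$ the Hilbert--Schmidt norm. Since $|\nabla G_m(x)|=\sqrt{2m}$, we have $|\nabla^jZ^*|\le(C\sqrt m)^jj!\,Z^*$. Fa\`a di Bruno's formula then gives $|\nabla^j\phi|\le(2Cj\sqrt m)^j$. If $\phi=\sum_n\phi_n$ is the Hermite expansion, then
$$
\E'|\nabla^j\phi|^2=\sum_nn(n-1)\cdots(n-j+1)\|\phi_n\|_2^2 .
$$
Taking $j=\lceil\ell^2\rceil$, we find $\sum_{n>\ell^7}\|\phi_n\|_2^2\le(C'/\ell^2)^j$. Hence there is a $Q$ as in Step 2 with
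$$
\|Q-\phi\|_2\le e^{-\ell^2}.
$$
Since $\psi\ll e^{30\ell}$ and $U$ is independent of $\mathbf B$, we may replace $Q$ by $\phi$ in the $\E'$-versions of (\ref{list}) with error $O(\theta)$.

\emph{Step 4: conclusion.} Take $\psi=\psi^\flat$ and $Z=Z[\psi^\flat]$. In the hybrid model $Z$ has conditional mean $Z^*$ given $\mathbf B$. By (\ref{cov}) and $\psi^\flat\le e^{2m-\Delta^3}$, its conditional variance is at most
$$
\pi\ell e^{-2m}\,\theta\eta^{-7}\int f^2\psi^\flat(G_m)^2dx\ll\sqrt\ell\,\eta^{-6}e^{-\Delta^3}Z^*\ll\epsilon^3Z^* .
$$
Since $1-\phi(1+Z/b)=(Z^*-Z)/(b+Z^*)$, the last quantity in (\ref{list}) is $O(\epsilon)$. As $Z\ge0$, we have $|b/(b+Z)-Q|\le|1-Q(1+Z/b)|$ for every $t$. Together with $\E Q=\E'\phi+O(\theta)$, this proves (a).

Take $\psi=\psi^\sharp$ and $b=1$. Then $(1-\phi)^2$ and $\phi^2Z^*$ are at most $\min(1,Z^*)$. So $\E(1-Q)^2$ and $\E Q^2Z[\psi^\sharp]$ are both $\ll\E\min(1,Z^*)+\theta$. If $Z[\psi^\sharp]>\delta$, then either $Q<\half$ or $Q^2Z[\psi^\sharp]>\delta/4$. This proves (b).
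\end{proof}

In the Gaussian model the truncation does little harm.

\begin{lemma}\label{gauss}
\begin{enumerate}
\item[(a)] $\E\min(1,Z^*[\exp-\psi^\flat])\ll\ell^{-1/3}$.
\item[(b)] For $A\ge1$, $\ \PP(Z^*[\psi^\flat]<\ell^{-25A-1})\ll_A\ell^{-A}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We have $\E\sup e^{G_j}\ll\E\int_Ie^{G_j}(1+|G_j'|)\ll e^{2j}$. So outside an event of probability $O(\ell^{-2})$ we have $G_j(x)\le2j+3\log\ell$ for all integers $j\le m$ and all $x\in I$. Fix $x$ and tilt the probability measure by $e^{G_m(x)-m}$. Then $Y_j=G_j(x)-2j$ is a centred Gaussian random walk. By the ballot theorem it stays below $3\log\ell$ up to time $m/2$ with probability $\ll\log\ell/\sqrt\ell$. Given this part of the path, $Y_m$ has density $\ll\ell^{-1/2}$. Also $(\exp-\psi^\flat)(G_m)\le e^{G_m}\min(1,e^{Y_m+\Delta^3})$. So the expectation of $Z^*[\exp-\psi^\flat]$ on our event is
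$$
\ll\sqrt\ell\cdot\frac{\log\ell}{\sqrt\ell}\cdot\frac1{\sqrt\ell}\int_{-\infty}^{3\log\ell}\min(1,e^{u+\Delta^3})\,du\ll\ell^{-1/3}.
$$

(b) Define $\xi>0$ by $\xi^2m=12A\log\ell$. Put $\beta=1-\xi$ and $W=\int fe^{\beta G_m-\beta^2m}dx$. The field $G_m$ has the law of $\beta G_m+\sqrt{1-\beta^2}\,\widetilde G_m$, with $\widetilde G_m$ an independent copy. So by Jensen's inequality and Lemma \ref{chaos},
$$
\E W^{-1}\le\E\Big(\int fe^{G_m-m}dx\Big)^{-1}\ll\sqrt\ell .
$$
The points with $|G_m-2\beta m|>\xi m$ contribute $\ll e^{-\xi^2m/4}=\ell^{-3A}$ to $\E W$. Hence, outside an event of probability $O(\ell^{-A})$, the remaining points contribute at least $\ell^{-A-1}$ to $W$. At these points $G_m\le2m-\xi m\le2m-\Delta^3$, and so
$$
2e^{-m}\psi^\flat(G_m)\ge e^{G_m-m}\ge e^{\beta G_m-\beta^2m-2\xi^2m}=\ell^{-24A}e^{\beta G_m-\beta^2m}.\qedhere
$$
\end{proof}

\subsection{End of the proof}

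By Lemma \ref{approx}, almost always
$$
\Xi(f)=Z[\psi^\flat]+Z[\psi^\sharp]+O(\epsilon^{1/3}).
$$
Since $\psi^\sharp\le\exp-\psi^\flat$, Lemmas \ref{transfer}(b) and \ref{gauss}(a) give $\PP(Z[\psi^\sharp]>\delta)\ll\delta^{-1}\ell^{-1/3}$. By Lemmas \ref{transfer}(a), \ref{gauss}(a) and \ref{chaos},
$$
\E\frac b{b+Z[\psi^\flat]}\to\E\frac b{b+\nu(f)}\qquad\text{for every }b>0 .
$$
The continuity theorem for Stieltjes transforms shows that $\Xi(f)\to\nu(f)$ in law. As $I$ and $f$ are arbitrary, $\Xi\to\nu$ in law.

It remains to bound the moments of $\log\Xi(f)$, since the indicator of an interval lies between two admissible functions $f$. For $\epsilon^{1/4}\le b\le1$ and $b'>0$, Lemma \ref{transfer}(a) gives
$$
\PP(\Xi(f)\le b/2)\ll_A b/b'+\PP(Z^*[\psi^\flat]<b')+\ell^{-A}.
$$
With $b'=\max(b^{1/2},\ell^{-1/6})$ the right side is $\ll b^{1/2}+\ell^{-1/6}$, by Lemmas \ref{chaos} and \ref{gauss}(a). With $b'=\ell^{-25A-1}$ and $b=\ell^{-26A-1}$ it is $\ll\ell^{-A}$, by Lemma \ref{gauss}(b). For $2\le b\le1/\epsilon$ we get in the same way
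$$
\PP(\Xi(f)\ge2b)\ll\E\frac{Z^*[\exp]}{b+Z^*[\exp]}+\ell^{-1/3}\ll b^{-1/2}+\ell^{-1/3}.
$$
Together with the last assertion of Lemma \ref{approx}, these bounds give
\begin{equation}\label{tails}
\PP(|\log\Xi(f)|>u)\ll e^{-u/2}+\ell^{-1/6},\qquad\PP(|\log\Xi(f)|>30A\log\ell)\ll_A\ell^{-A}.
\end{equation}
Lemma \ref{crude} and Jensen's inequality give $\E|\log\Xi(f)|^{2k}\ll\ell^{2k}$. Taking $A=2k$, we conclude that
$$
\E|\log\Xi(f)|^k\ll_k1+\ell^{-1/6}(\log\ell)^k+\ell^k\ell^{-A/2}\ll_k1 .
$$
This proves Proposition A.\qed

\section{Deduction of Theorem \ref{T1}}

Let $q=2$ and fix $B>0$. We check that $\mu_B$ and $\mu_*$ satisfy the hypotheses of Proposition B. Fix $0<a\le1$. On bounded intervals, both magnifications have the form
\begin{equation}\label{form}
\tilde\mu(dx)=C\,e^{X_a(x)}\,a^{-2}\,\Xi_a(a\,dx),
\end{equation}
where $\Xi_a\to\nu$ in law and each $\log\Xi_a(I)$ has bounded moments.

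For $\mu_*$ we take
$$
C=C_*=\frac1{e^\gamma N},\qquad X_a(x)=2\Re\sum_{n\le aN}\frac{g_nz_0^ne^{ixn/N}}{\sqrt n}.
$$
Up to a factor $1+o(1)$, $\Xi_a$ has the law of $\lim_m\nu_{aN,m}$. So Lemma \ref{chaos} and Fatou's lemma apply.

For $\mu_B$ we take
$$
C=C_\zeta=\frac1{e^\gamma\theta\sqrt{\pi\ell}},\qquad X_a(x)=-2\sum_{p\le y^a}\log|1-p^{-s_x}|,
$$
with $t-x/\tau$ reduced modulo $T$ into $[T,2T)$. We apply Proposition A with $a\theta$ in place of $\theta$. The term $T^{-B}$ has no effect, since $X_a$ has moments $(\log L)^{O(1)}$. The reduction modulo $T$ has no effect either. It matters only on an event of probability $O((1+|x|)/N)$, and $|\log\tilde\mu_B(I)|\ll L$ always.

In both cases, using Lemma \ref{mv} in the second,
\begin{equation}\label{X}
\E X_a(0)=o(1),\quad\E\sup_{x\in I}|X_a(x)-X_a(0)|^8\ll_Ia^8,\quad\E|X_1(x)-X_1(0)|^8\ll\log^4(2+|x|).
\end{equation}
The last bound comes from $\sum_{p\le y}|p^{ix/\tau}-1|^2/p\ll\log(2+|x|)$ and its analogue for the sum over $n\le N$.

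Since $z_0$ is uniform, the law of $\log\tilde\mu(I+x)-X_1(x)$ does not depend on $x$. So (\ref{form}) with $a=1$ and (\ref{X}) give (\ref{tame}). In particular both families $\sigma_i$ are tight. For smooth $f\ge0$ with compact support, (\ref{form}) and (\ref{X}) show that $\log\sigma_i(f)$ differs by $O(a)$ in mean from
$$
\log\Big(\int f(x/a)\,d\Xi_a(x)\Big/\Xi_a([0,a])\Big).
$$
The limit law of this variable is the same for both measures. Letting $a\to0$, we see that the $\sigma_i$ have the same limit along any subsequence on which both converge. Likewise
$$
\E\log\tilde\mu([0,1])=\log C+\E\log\big(a^{-2}\nu([0,a])\big)+O(a)+o(1).
$$
Letting $a\to0$, we get $\E\log\tilde\mu_B([0,1])-\E\log\tilde\mu_*([0,1])=\log(C_\zeta/C_*)+o(1)$.

Now apply Proposition B with the two measures in both orders, use Lemma \ref{exact}, and let $s'-s\to0$. For each fixed $s\in(\half,\frac32)$ we obtain
$$
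h_{sN}(\mu_B)\sim\frac{C_\zeta}{C_*}\cdot\frac1{sN}=\frac1{s\,\theta\sqrt{\pi\ell}} .
$$
By Lemma \ref{wrap}, $\mathcal J_2\sim1/(\theta\sqrt{\pi\ell})$. Since $\mathcal I(M)^{1/2}$ differs from $(\frac1T\int|\zeta M|^2)^{1/2}$ by at most $1$, the bounds in Theorem \ref{T1} follow.

Finally, let $M$ be the mollifier built in Lemma \ref{wrap} from $\mu_{1/4}$. It has $a(1)=1$, mean exactly $1$, and mean square $\ll_\theta T^{1/4}$. Let $W$ be a smooth cutoff of $[T,2T]$ with transitions of length $\sqrt T$. By Cauchy--Schwarz, $\int_T^{2T}(1-W)(|\zeta M|+|M|)\,dt=o(T)$. Also $\zeta(s)-1=\sum_{2\le n\le2T}n^{-s}+O(T^{-1/2})$ on our segment, and the product of this sum with $M$ has no frequency smaller than $\log2$ in absolute value. So $\int W(\zeta-1)M\,dt=o(T)$, and $\zeta M$ has mean $1+o(1)$.\qed

\section{Proof of Theorem \ref{T2}}

Here a rougher form of Proposition B is enough. Its upper bound is a multiplier construction of Beurling--Malliavin type.

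\begin{lemma}\label{rough}
Let $\mu$ be a fixed measure on the circle. Let $A$ be a positive function of $z_0$ with $\log A$ integrable, and put $\Gamma=\Gamma(\tilde\mu/A)$. Then for $N\le n\le2N$,
$$
\log h_{n,q}(\mu)=\E\log A+O_q(1+\E\Gamma).
$$
\end{lemma}

\begin{proof}
If $\deg F\le2N$, Lemma \ref{sampling} gives
$$
|F(z_0)|^q\ll e^\Gamma A^{-1}\int|F(z_0e^{ix/N})|^qe^{-|x|^{1/2}}d\tilde\mu(x).
$$
The integral has mean $\ll\int|F|^qd\mu$. Take logarithms, average over $z_0$, and use $\E\log|F(z_0)|\ge\log|F(0)|$. This gives the lower bound.

For the upper bound let $\Omega(z_0)=\int e^{-2|x|^{1/2}}d\tilde\mu(x)$, so that $\Omega\ll Ae^\Gamma$. Let $F_0$ be the outer function with $|F_0|^q=1/\Omega$ on the circle. Then
$$
F(z)=\frac13\int_\R F_0(ze^{-ix/N})\,\kappa(x/3)\,dx
$$
is a polynomial of degree at most $N$, and $|F(0)|^q=\exp(-\E\log\Omega)$. By H\"older's inequality and Fubini's theorem,
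$$
\int|F|^qd\mu\ll\iint\frac{e^{-2|x|^{1/2}}}{\Omega(ze^{-ix/N})}\,dx\,d\mu(z)=1.\qedhere
$$
\end{proof}

Let $q=2k$, and keep the notation of Section 3. We claim that almost always
\begin{equation}\label{high}
\int_I|\zeta/E|^{2k}dx=\theta^{1-2k}\exp\big(O(\ell^{2/3})\big).
\end{equation}
By (\ref{tails}), almost always $\epsilon^{1/10}\le\Xi(f)\ll\Xi(I)\le\epsilon^{-1}$. The upper bound in (\ref{high}) follows from this and the first part of Lemma \ref{crude}.

For the lower bound let $H=2m-\ell^{2/3}$ and $\alpha=\ell^{2/3}/2m$. Then $\psi_H(u)\le e^{u-\alpha(u-H)}$, so $\E\psi_H(G_m)\le\exp(m-\ell^{1/3}/4)$. By Lemma \ref{transfer}(c), almost always $Z[\psi_H]\le\epsilon$. Where $S\le H$ we have $e^S\le2\psi_H(S)$. So by (\ref{split}) these points contribute $O(\epsilon^{1/2})$ to $\Xi(f)$. Hence the set $I'=\{x\in I:S>H\}$ almost always satisfies
$$
\int_{I'}|\zeta/E|^2dx\ge\epsilon/\theta .
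$$
On $I'$ we have $\psi_H(S)\ge e^H/2$. So Lemma \ref{transfer}(c) gives $\E|I'|\ll e^{m-H}$, and almost always $|I'|\le\theta\exp(3\ell^{2/3})$. H\"older's inequality on $I'$ completes the proof of (\ref{high}).

On the exceptional event, Lemma \ref{crude} controls the logarithm of the integral in (\ref{high}). Take $\mu=\mu_B$ and $A=\theta^{1-2k}e^{kX_1(0)}$. Arguing as in Section 4, we get from (\ref{high}) and (\ref{X})
$$
\E\big(|\log(\tilde\mu_B(I_j)/A)|-C\ell^{2/3}\big)_+^8\ll\log^4(2+|j|)
$$
for some $C=C(k)$. So $\E\Gamma\ll\ell^{2/3}$ by (\ref{Gam}). Since $\E X_1(0)=o(1)$, Lemmas \ref{rough} and \ref{wrap} give $\mathcal J_{2k}=\theta^{1-2k}\exp(O(\ell^{2/3}))$. The theorem follows by the triangle inequality in $L^{2k}$.\qed

\section{Proof of Proposition B}

We first express $h_n$ through the reproducing kernel
$$
K_n(z)=\max_{\deg F\le n}\ |F(z)|^2\Big/\int|F|^2d\mu .
$$

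\begin{lemma}\label{sandwich}
Let $0<\rho<1$, and let $J_n$ be the average of $\log((1-\rho^2)K_n(z))$ over $|z|=\rho$. Then for integers $n,n'\ge0$,
$$
J_n\le-\log h_n(\mu)\le J_{n+n'}-\log(1-\rho^{2n'+2}).
$$
\end{lemma}

\begin{proof}
Let $\varphi_n$ be the orthonormal polynomial of degree $n$, and $\varphi_n^*$ its reversal. Then $\varphi_n^*$ has norm $1$, has no zeros in the closed disc, and satisfies $|\varphi_n^*(0)|^2=1/h_n$. So $\log|\varphi_n^*|^2$ has average $-\log h_n$ on $|z|=\rho$. The Christoffel--Darboux formula \cite[\S2.2]{Simon} reads
$$
(1-|z|^2)K_n(z)=|\varphi_n^*(z)|^2-|z\varphi_n(z)|^2 .
$$
This gives the first inequality.

For the second, let $p_z(v)=\sum_{j\le n'}(\overline zv)^j$ and $\Sigma=p_z(z)=(1-\rho^{2n'+2})/(1-\rho^2)$. Testing $K_{n+n'}(z)$ with $\varphi_n^*p_z$ gives
$$
|\varphi_n^*(z)|^2\,\Sigma^2\le K_{n+n'}(z)\int|\varphi_n^*p_z|^2d\mu .
$$
The integral has average $\Sigma$ over $|z|=\rho$. Take logarithms, average, and apply Jensen's inequality.
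\end{proof}

Fix $Y>0$ and take $\rho=e^{-Y/N}$. For $\half\le s\le\frac32$ put
$$
k_i(s)=\max_f\ |f(iY)|^2\Big/\int_{[-\pi N,\pi N)}|f|^2d\sigma_i ,
$$
where $f$ runs over the non-zero combinations of $e^{ij\xi/N}$ with $0\le j\le sN$. For the measure $\mu_i$ we have $K_{sN}(\rho z_0)=2\pi Nk_i(s)/A_i$. Hence
\begin{equation}\label{Jk}
\E J_{sN}(\mu_i)=\E\log k_i(s)-\E\log A_i+\log(4\pi Y)+o(1).
\end{equation}

\begin{lemma}\label{compare}
If $\half\le s_1<s_2\le\frac32$, then $\E\log k_1(s_1)\le\E\log k_2(s_2)+o(1)$.
\end{lemma}

\begin{proof}
Write $\Gamma_i=\Gamma(\sigma_i)$. By (\ref{tame}) and (\ref{Gam}), $\E\Gamma_i^2\ll1$. By Lemma \ref{sampling} and periodicity, an admissible $f$ with $\int_{[-\pi N,\pi N)}|f|^2d\sigma_i=1$ satisfies
\begin{equation}\label{growth}
|f(\xi)|^2\ll_Ye^{\Gamma_i+2|\xi|^{1/2}}\qquad(|\Im\xi|\le Y+1).
\end{equation}
So $k_i(s)\ll e^{\Gamma_i}$.

Let $u(\xi)=\int_0^1e^{iv\xi}u_0(v)\,dv$, where $u_0$ is a Gevrey probability density chosen so that $u(\xi)\ll e^{-|\xi|^{2/3}}$ in horizontal strips. Suppose $g$ has spectrum in $[0,s]$ and $g(\xi)\ll e^{-|\xi|^{3/5}}$ for $|\Im\xi|\le Y$. By Poisson summation,
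$$
g_N(\xi)=\sum_{j\in\mathbb Z}g(\xi+2\pi Nj)
$$
is admissible for $k_i(s)$. Moreover $g_N-g\ll e^{-N^{3/5}}$ for $|\Re\xi|\le\pi N$, $|\Im\xi|\le Y$. The choice $g(\xi)=u(\xi/2)$ gives $k_i(s)\gg e^{-\Gamma_i}$. Thus $|\log k_i(s)|\le\Gamma_i+O_Y(1)$, and these variables are uniformly integrable.

It suffices to prove the lemma along some subsequence of any given sequence. Pass to a subsequence on which each pair $(\sigma_i,\Gamma_i)$ converges in law. Apply Skorokhod's representation theorem to each pair, and glue the two couplings along the common limit $\sigma$. We may then assume that, almost surely, $\sigma_1,\sigma_2\to\sigma$ and $\Gamma_1,\Gamma_2$ stay bounded. By uniform integrability it is enough to show that then
$$
\limsup k_1(s_1)\le\liminf k_2(s_2).
$$

Take extremal functions for $k_1(s_1)$, of norm $1$, along a subsequence that attains the upper limit. By (\ref{growth}) and Montel's theorem we may assume that they converge locally uniformly in $|\Im\xi|<Y+1$. The limit $f$ satisfies
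$$
\int|f|^2d\sigma\le1,\qquad|f(iY)|^2=\limsup k_1(s_1).
$$
For $0<\delta<s_2-s_1$ put $g(\xi)=f(\xi)u(\delta\xi)$. By (\ref{growth}), $g(\xi)\ll e^{-|\xi|^{3/5}}$, and $g$ is a limit in $L^1(\R)$ of functions with spectrum in $[0,s_2]$. So $g_N$ is admissible for $k_2(s_2)$. Since $\Gamma_2$ is bounded, $\sigma_2\to\sigma$, and $|u|\le1$ on $\R$,
$$
\int_{[-\pi N,\pi N)}|g_N|^2d\sigma_2\to\int|g|^2d\sigma\le1 .
$$
Therefore $\liminf k_2(s_2)\ge|f(iY)\,u(i\delta Y)|^2$. Let $\delta\to0$.
\end{proof}

To finish, let $s<s''<s'$. Apply in turn the second inequality of Lemma \ref{sandwich} to $\mu_1$, Lemma \ref{compare}, and the first inequality of Lemma \ref{sandwich} to $\mu_2$. By (\ref{Jk}), and writing $\delta_Y=-\log(1-e^{-2(s''-s)Y})$,
\begin{align*}
-\E\log\frac{h_{sN}(\mu_1)}{A_1}
&\le\E\log k_1(s'')+\log(4\pi Y)+\delta_Y+o(1)\\
&\le\E\log k_2(s')+\log(4\pi Y)+\delta_Y+o(1)\\
&\le-\E\log\frac{h_{s'N}(\mu_2)}{A_2}+\delta_Y+o(1).
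\end{align*}
Since $\delta_Y\to0$ as $Y\to\infty$, Proposition B follows.\qed

\end{document}
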